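\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\newtheorem*{thm2}{Theorem}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Degree four invariants of central simple algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

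\begin{abstract}
We determine the cohomological invariants of degree $4$ of the complex
group $\PGL_n$, for every $n$. It follows that the centre of the
generic division algebra has no unramified cohomology in degree $4$.

We also obtain the Chow group of codimension $3$ cycles on $B\PGL_n$.
\end{abstract}

\section{Introduction}

{\em Varieties and algebraic groups are defined over $\C$, and every
field is an extension of $\C$. We identify the roots of unity with
$\Q/\Z$, so that Tate twists may be left out of Galois cohomology. We
write $H^i(K)$ for $H^i(K,\Q/\Z)$. By the norm residue theorem,
$H^i(K,\Z/m)$ is the $m$-torsion subgroup of $H^i(K)$.}

\subsection{Invariants of matrices}

Let $\PGL_n$ act by conjugation on pairs of $n\times n$ matrices, and
put
$$C_n=\C(M_n\times M_n)^{\PGL_n}.$$
This field is the centre of the generic division algebra of degree
$n$. It is an old problem to decide whether it is rational, or at
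least stably rational, over $\C$.

The field $C_n$ is rational for $n\le 4$ (Procesi, Formanek), stably
rational when $n$ divides $420$ (Katsylo, Schofield, Bessenrodt and Le
Bruyn), and retract rational when $n$ is prime (Saltman); see
\cite{cts} for a survey. Belmans \cite{belmans} has recently proved
that $C_5$ is rational. When $n$ is divisible by $8$ or by the square
of an odd prime, even retract rationality is unknown.

The standard obstructions are the unramified cohomology groups
$$H^i_\nr(C_n)\subset H^i(C_n),$$
made of the classes which have no residue at any discrete valuation
trivial on $\C$. For $i>0$ they are zero for a retract rational field.
Saltman proved that $H^2_\nr(C_n)=0$ in \cite{saltman2}, and that
$H^3_\nr(C_n)=0$ in \cite{saltman3}. Our purpose is to compute the
next group.

\subsection{Cohomological invariants of $\PGL_n$}

For a linear algebraic group $G$, let $Inv^i(G)$ be the group of
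natural transformations $H^1(-,G)\to H^i(-)$, as in \cite{gms}. An
element of $Inv^i(\PGL_n)$ thus attaches a Galois cohomology class to
each central simple algebra of degree $n$. The group $H^i_\nr(C_n)$
embeds in $Inv^i(\PGL_n)$.

In degree $2$ the only invariants are the multiples of the Brauer
class, and in degree $3$ there are none (Merkurjev \cite{merkurjev}).
In degree $4$, Rost, Serre and Tignol \cite{rst} extracted an invariant
of $\PGL_4$ from the trace form. Their construction extends to all
$n$ divisible by $4$, and we call the resulting invariant $f$
(see \S\ref{subsec:f}). The mod $2$ invariants of $\PGL_4$ were
classified by Rost, see Berhuy \cite{berhuy}.

\subsection{Cycles on classifying spaces}

Invariants of $G$ are related to the kernel of the cycle map on
Totaro's Chow ring $CH^*BG$ \cite{totaro}. For invariants of degree $3$
and cycles of codimension $2$, this is exploited in \cite{guillot} and
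\cite{peyre}. We shall use the corresponding relation in degree $4$ and
codimension $3$, which comes from an exact sequence of Kahn
\cite{kahn}. (For invariants of tori in degree $4$, see \cite{dl}.)

Following an idea familiar from the work of Karpenko \cite{karpenko},
we then bound the torsion in the Chow group by means of $K$-theory. For
$B\PGL_n$, the $K$-theory is given by a ring of symmetric Laurent
polynomials, and transfers from subgroups of maximal rank allow an
induction on $n$.

\subsection{Results}

Our main result gathers \ref{thm:main}, \ref{coro:nr} and
\ref{coro:chow} below.

\begin{thm2}
Let $n\ge 2$.
\begin{enumerate}
\item If $4$ divides $n$, then $Inv^4(\PGL_n)$ has order $2$ and is
generated by $f$. Otherwise $Inv^4(\PGL_n)=0$.
\item $H^4_\nr(C_n)=0$.
\item For $n\ge 3$, the group $CH^3B\PGL_n$ is isomorphic to $\Z$ if
$n$ is odd, to $\Z\oplus\Z/2$ if $n\equiv 2\bmod 4$, and to
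$\Z\oplus(\Z/2)^2$ if $4$ divides $n$. The kernel of its cycle map is
isomorphic to $Inv^4(\PGL_n)$.
\end{enumerate}
\end{thm2}

We do not decide the rationality of $C_n$. What the theorem says is
that an obstruction coming from unramified cohomology would have to be
of degree at least $5$.

Most of the work concerns the prime $2$, and the critical case is
$n=8$. There the induction leaves two possible new invariants, which
have to be excluded by separate arguments. One of them is
$A\mapsto f(A^{\otimes 2})$, and it is dealt with by a computation with
trace forms. The other is killed by a relation between representations
of $\GL_2\times\GL_6$.

\subsection{Organization of the paper}

In section \ref{sec:rep} we identify $Inv^4(\PGL_n)$ with the torsion
in a quotient of the representation ring. Section \ref{sec:trace}
contains what we need about trace forms. Transfers are introduced in
section \ref{sec:transfer}, and the induction is carried out in section
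\ref{sec:end}.

\smallskip
\noindent{\em Notations \& Conventions.} The representation ring of $H$
is $R(H)$, and $\Sym_n$ is the symmetric group. The class of
$a\in K^\times$ in $H^1(K,\Z/2)$ is $(a)$, and $[A]$ is the Brauer class
of an algebra $A$. We write $\pf{a_1,\ldots,a_r}$ for the Pfister form
$\qf{1,a_1}\otimes\cdots\otimes\qf{1,a_r}$, and $\tr_{L/K}$ for the
transfer of quadratic forms along the trace of an \'etale algebra
$L/K$. The $e_i:I^iK\to H^i(K,\Z/2)$ are the usual homomorphisms, and
the $w_i$ are the Stiefel--Whitney classes. Since $K$ contains $\C$,
one has $(a)(a)=0$, and the Witt ring of $K$ is killed by $2$.

\section{From invariants to representations}\label{sec:rep}

\subsection{Classifying spaces}\label{subsec:class}

Let $H$ be a linear algebraic group. Choose a representation $V$ and an
open subset $V^0$ on which $H$ acts freely, with quasi-projective
quotient, such that $V-V^0$ has large codimension. We put $BH=V^0/H$.
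The groups considered below do not depend on this choice, and they are
functorial in $H$; see \cite{totaro}. By a theorem of Totaro
(\cite{gms}, Appendix C),
$$Inv^i(H)=H^0(BH,\mathcal{H}^i),$$
where $\mathcal{H}^i$ is the Zariski sheaf associated with
$H^i_\et(-,\Q/\Z)$. In particular an invariant is determined by its
value on the generic torsor.

For a smooth variety $X$ we shall need the following facts about
motivic cohomology and its \'etale version. They are consequences of
the norm residue theorem, see \cite{kahn}, \S 2.

\begin{enumerate}
\item The two versions agree after tensoring with $\Q$, and there are
exact sequences
$$0\to H^{i}_\et(X,\Z(j))\otimes\Q/\Z\to H^{i}(X,\Q/\Z)\to
H^{i+1}_\et(X,\Z(j))_\tors\to 0.$$
\item One has $H^1(X,\mathcal{K}_2)=H^3(X,\Z(2))=H^3_\et(X,\Z(2))$, and
$CH^2X$ injects into $H^4_\et(X,\Z(2))$.
\item There is a natural exact sequence
$$H^5(X,\Z(3))\to H^5_\et(X,\Z(3))\to H^0(X,\mathcal{H}^4)\to CH^3X\to
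H^6_\et(X,\Z(3)).$$
\end{enumerate}

When $H$ is connected and reductive, we have in addition:

\begin{enumerate}
\setcounter{enumi}{3}
\item For $j\le 2$, the space $H^{2j+1}(BH,\Q(j+1))$ is spanned by the
products of elements of $CH^jBH$ with elements of $\C^\times$.
\end{enumerate}

Indeed, this holds for a Borel subgroup, whose classifying space has
the motivic cohomology of a product of projective spaces in this range.
If $\pi$ is the projection from that space to $BH$, and $c$ is the top
Chern class of the relative tangent bundle, then
$x\mapsto\pi_*(c\cdot\pi^*x)$ is multiplication by the order of the
Weyl group. Property (4) follows.

\subsection{The geometric filtration}\label{subsec:filtration}

We identify $R(H)$ with the Grothendieck group of $H$-equivariant
coherent sheaves on $V$. For $i\le 4$, let $F^i=F^iR(H)$ be generated
by the sheaves whose support has codimension $\ge i$. Then
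$R(H)/F^4=K_0(BH)/F^4K_0(BH)$. This filtration is compatible with
products, and with pullbacks along homomorphisms. There are natural
surjections
$$CH^iBH\to F^i/F^{i+1},$$
whose kernels are killed by $(i-1)!$ (\cite{fulton}, 15.1.5 and
15.3.6). Combining the case $i=3$ with property (3), we obtain a
homomorphism
$$\theta: Inv^4(H)\to R(H)/F^4,$$
which is natural in $H$.

Suppose that $H$ is connected and reductive, with maximal torus $T$. If
$x\in R(H)$ has the weight $\chi$ with multiplicity $n_\chi$, we put
$$s_i(x)=\sum_\chi n_\chi\,\chi^i,$$
an element of the $i$-th symmetric power of the character lattice.

\begin{lem}\label{lem:ch}
Let $H$ be connected and reductive. If $s_i(x)=0$ for $0\le i\le 2$,
then $x\in F^3$. The class of $x$ in $R(H)/F^4$ is torsion if and only
if $s_i(x)=0$ for $0\le i\le 3$.
\end{lem}

\begin{proof}
The group $CH^iBH\otimes\Q$ injects into $CH^iBT\otimes\Q$, where the
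$i$-th component of the Chern character of $x$ becomes $s_i(x)/i!$.
This gives the second statement. For the first, it remains to see that
$CH^iBH$ is torsion-free for $i\le 2$. The group $CH^1BH$ is the
character group of $H$. By (1) and (2), the torsion in $CH^2BH$ is a
subquotient of $H^3(BH,\Q/\Z)$. Now $BH$ is simply connected and
$\pi_3(BH)=\pi_2(H)=0$, so $H_3(BH,\Z)=0$ by the Hurewicz theorem.
\end{proof}

\subsection{The case of $\PGL_n$}

Put $G=\PGL_n$. By Gu \cite{gu}, Theorem 1.1, we have
$$H^3(BG,\Z)=\Z/n,\qquad H^4(BG,\Z)=\Z,\qquad H^5(BG,\Z)=0,$$
while $H^2(BG,\Z)=0$ and the torsion subgroup of $H^6(BG,\Z)$ has order
$\gcd(2,n)$. Hence $H^2(BG,\Q/\Z)=\Z/n$, and $H^5(BG,\Q/\Z)$ has order
$\gcd(2,n)$.

\begin{prop}\label{prop:theta}
The map $\theta$ is an isomorphism from $Inv^4(G)$ onto the torsion
subgroup of $R(G)/F^4$. Moreover
$$(CH^3BG)_\tors\cong Inv^4(G)\oplus\Z/\gcd(2,n),$$
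and the first summand is the kernel of $CH^3BG\to H^6(BG,\Z)$.
\end{prop}

\begin{proof}
\noindent{\em Step 1.} We show that the first map in (3) is surjective
for $X=BG$. Let $J=H^5_\et(BG,\Z(3))$. By (1), the divisible group
$J\otimes\Q/\Z$ embeds in a finite group, so it is zero. Thus
$J/J_\tors=J\otimes\Q$. Since $\C^\times$ is divisible, (4) shows that
$CH^2BG\otimes\C^\times$ maps onto this quotient. As for $J_\tors$, it
is the image of $H^4(BG,\Q/\Z)=H^4(BG,\Z)\otimes\Q/\Z$, and
$CH^2BG\otimes\Q/\Z$ maps onto the latter group. So $J_\tors$ is
generated by products of cycles with roots of unity. All these classes
come from $H^5(BG,\Z(3))$.

We may therefore identify $Inv^4(G)$ with the kernel of
$CH^3BG\to H^6_\et(BG,\Z(3))$. Its elements have cycle class zero
modulo every integer, hence also in $H^6(BG,\Z)$. By (1), its index in
$(CH^3BG)_\tors$ is at most $\gcd(2,n)$.

\smallskip
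\noindent{\em Step 2.} Let $Z$ be the kernel of $CH^3BG\to F^3/F^4$. In
the Brown--Gersten--Quillen spectral sequence \cite{quillen} the units
survive, so $Z$ is the image of the differential
$$d_2:H^1(BG,\mathcal{K}_2)\to CH^3BG.$$
Since $CH^1BG=0$, properties (1), (2) and (4) show that the source is a
quotient of $H^2(BG,\Q/\Z)=\Z/n$. Let $u$ be the generator given by the
extension $\SL_n\to\PGL_n$. Then $Z$ is generated by $d_2(u)$, and its
order divides $\gcd(2,n)$.

\smallskip
\noindent{\em Step 3.} Let $n$ be even. We claim that $d_2(u)$ has a
nonzero cycle class. Consider the subgroup $\Gamma=(\Z/n)^2$ of $G$
generated by two matrices whose commutator is a primitive $n$-th root
of unity. The restriction of $u$ generates $H^2(\Gamma,\Q/\Z)=\Z/n$. It
also generates $H^1(B\Gamma,\mathcal{K}_2)$, by (1) and (2), since this
group is torsion by a transfer argument.

Write $R(\Gamma)=\Z[a,b]/((1+a)^n-1,(1+b)^n-1)$. Multiply the first
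relation by $b$, the second by $a$, and subtract. This gives
$$\binom{n}{2}(a^2b-ab^2)\in F^4R(\Gamma).$$
The corresponding element of
$CH^*B\Gamma=\Z[\alpha,\beta]/(n\alpha,n\beta)$ is nonzero. So $d_2$ is
nonzero for $B\Gamma$, and $d_2(u)$ has a nonzero restriction to
$CH^3B\Gamma$. This group injects into $H^6(B\Gamma,\Z)$, whence the
claim.

For every $n$, it follows that $(CH^3BG)_\tors=Inv^4(G)\oplus Z$, with
$Z$ of order $\gcd(2,n)$. Hence $Inv^4(G)$ maps isomorphically onto the
torsion in $F^3/F^4$. This is all the torsion in $R(G)/F^4$, by lemma
\ref{lem:ch}. Finally the cycle map is injective after tensoring with
$\Q$, so its kernel is $Inv^4(G)$.
\end{proof}

We shall work one prime at a time, using the next lemma.

\begin{lem}\label{lem:primary}
Let $p$ be a prime, and let $q$ be the largest power of $p$ dividing
$n$. The $p$-primary parts of $Inv^4(\PGL_n)$ and $Inv^4(\PGL_q)$ are
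isomorphic. They are zero if $q\le p$.
\end{lem}

\begin{proof}
To an algebra $A$ of degree $n$ we associate its primary component
$A_p$, of degree $q$. To an algebra $B$ of degree $q$ we associate
$M_{n/q}(B)$. One composition is the identity. For the other, note that
$A$ and $M_{n/q}(A_p)$ become isomorphic over an extension of degree
prime to $p$. This proves the first statement.

An algebra of degree $p$ becomes a symbol algebra $(a,b)_p$ over an
extension of degree prime to $p$. A symbol algebra is defined over the
subfield $\C(a,b)$, which has cohomological dimension $\le 2$, so every
invariant of degree $4$ vanishes on it.
\end{proof}

\section{Trace forms}\label{sec:trace}

\subsection{The invariant $f$}\label{subsec:f}

Let $A$ be a central simple $K$-algebra whose degree $n$ is divisible
by $4$, and let $T_A$ be the quadratic form $x\mapsto Trd(x^2)$. It
lies in $I^2K$, and $e_2(T_A)=\frac n2[A]$ (see \cite{lm}). The algebra
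$A^{\otimes n/2}$ has index at most $2$, so this is the class of a
quaternion algebra. Let $q_A$ be its norm form.

The form $T_A-q_A$ lies in $I^3K$, and its class in $H^3(K,\Z/2)$ is an
invariant of $\PGL_n$. By \cite{merkurjev}, every normalized invariant
of degree $3$ of $\PGL_n$ is the product of $[A]$ with a scalar from the
base field; over $\C$ it is zero. So $T_A-q_A\in I^4K$, and we put
$$f(A)=e_4(T_A-q_A).$$

The usual basis of a symbol algebra $(a,b)_m$, with $m$ even, shows
that its trace form is Witt equivalent to $\pf{a,b}$. It follows that
over the rational field $\C(t_1,\ldots,t_4)$ we have
$$f\big((t_1,t_2)_{n/2}\otimes(t_3,t_4)_2\big)=(t_1)(t_2)(t_3)(t_4)\ne
0.\qquad(\dagger)$$

The following is essentially part of Rost's classification
\cite{berhuy}. We give the short argument, since we use coefficients in
$\Q/\Z$.

\begin{lem}\label{lem:four}
$Inv^4(\PGL_4)=\{0,f\}$.
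\end{lem}

\begin{proof}
Let $A$ be the generic algebra of degree $4$, with centre $K$. By
\cite{rst}, the form $T_A-q_A$ is Witt equivalent to a $4$-fold Pfister
form $\varphi$, and $A$ is a symbol algebra over any extension which
splits $\varphi$. So the value at $A$ of an invariant of degree $4$ lies
in the kernel of $H^4(K)\to H^4(K(\varphi))$. This kernel is killed by
$2$, since a quadric has points of degree $2$. By \cite{ovv}, Theorem
2.1, it is generated by $e_4(\varphi)=f(A)$.
\end{proof}

\subsection{Squares of algebras of degree $8$}

\begin{prop}\label{prop:square}
Let $A$ and $B$ be central simple $K$-algebras of degrees $8$ and $4$,
with $[B]=2[A]$. Then $f(B)=0$.
\end{prop}

\begin{proof}
The rule $A\mapsto f(B)$ is an invariant of $\PGL_8$, so we may assume
that $A$ is generic, and in particular a division algebra. Extensions
of odd degree preserve this last property, and are injective on mod $2$
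cohomology. So we may also assume that every finite extension of $K$ is
a tower of quadratic extensions.

\smallskip
\noindent{\em Step 1.} We begin with a classical observation (compare
\cite{rs}). Over such a field, let $D$ be a central division algebra of
degree $\ge 4$, and let $K(x)$ be a quadratic subfield, with
$x^2\in K$. Then some other quadratic subfield commutes with $x$.
Indeed, choose $v\ne 0$ with $vx=-xv$. If $v^2\notin K$, take a
quadratic subfield of $K(v^2)$. If $v^2\in K$, then $x$ and $v$
generate a quaternion algebra, and we take a quadratic subfield of its
centralizer.

Thus $A$ contains two distinct commuting subfields $L=K(\sqrt a)$ and
$K(\sqrt d)$. Apply the observation again, over $L$, to the centralizer
of $L$ and its subfield $L(\sqrt d)$. We obtain $L'=L(\sqrt z)$ such
that $L'(\sqrt d)$ is a maximal subfield of $A$. Hence
$$[A_{L'}]=(d)(y)$$
for some $y\in L'^\times$. After multiplying $y$ by a general square,
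and then $z$ by a square, we may assume that $y=\alpha+\sqrt z$ with
$\alpha\in L^\times$. Put $b=N_{L'/L}(y)$ and $c=N_{L'/K}(y)$. Taking
corestrictions, we find
$$[B_L]=(d)(b),\qquad 2[B]=(d)(c).$$
Also $L'$ splits $B$, so we may regard $L'$ as a subalgebra of $B$.

\smallskip
\noindent{\em Step 2.} We compute $T_B$ in the Witt ring. For
$w\in L'^\times$, put $\rho_w=\tr_{L'/K}\qf w$. Write
$L'\otimes_KL'=L'\times\tilde P$, and let $P\subset\tilde P$ be the
subalgebra fixed by the switch. The \'etale algebras $\tilde P$ and $P$
correspond to the ordered and unordered pairs of distinct embeddings of
$L'$. Let $w^{(2)}\in P$ be the component of $w\otimes w$.

Let $B'$ be the orthogonal complement of $L'$ in $B$; it is a
$\tilde P$-module. Over a separable closure, $B$ is a matrix algebra in
which $L'$ is the diagonal and $B'$ is the off-diagonal part. The
products $x_{ij}x_{ji}$ define a quadratic form $\psi:B'\to P$, and
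$T_B=\rho_1+\tr_{P/K}(\psi)$. The sums of two diagonal matrix units
define an idempotent $e\in B\otimes P$. The quaternion $P$-algebra
$e(B\otimes P)e=\tilde P\oplus B'$ has the norm form
$N_{\tilde P/P}-\psi$, and its Brauer class is
$$[B_P]=\cor_{\tilde P/P}[A_{\tilde P}]=(d)(y^{(2)}).$$
Now $N_{\tilde P/P}\cong\tr_{\tilde P/P}\qf 1$, and
$\rho_1+\tr_{\tilde P/K}\qf 1=\rho_1\otimes\rho_1=0$. Therefore
$$T_B=\pf d\cdot\tr_{P/K}\qf{1,y^{(2)}}.$$

The restriction of $\rho_w\otimes\rho_w$ to the symmetric tensors
$L'\times P$ is $\rho_1+\tr_{P/K}\qf{w^{(2)}}$. Using an orthogonal
basis for $\rho_w$, we see that it is also Witt equivalent to the
exterior square $\lambda^2\rho_w$. So
$$T_B=\pf d\cdot(\lambda^2\rho_1+\lambda^2\rho_y).$$

For a form $\rho=\qf{r_1,\ldots,r_4}$, put
$$\pi(\rho)=\qf 1+\lambda^2\rho+\qf{\det\rho}=\pf{r_1r_2,r_1r_3,r_1r_4}.$$
Expanding the symbol gives $e_3(\pi(\rho))=w_3(\rho)$. If
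$\delta=\det\rho_1$, then $\det\rho_y=\delta c$. Since $q_B=\pf{d,c}$,
we obtain
$$T_B-q_B=\pf d\cdot\big(\pi(\rho_1)+\pi(\rho_y)\big)+\pf{d,\delta,c}.$$
The last term lies in $I^4K$, because the others do, so it vanishes by
the Arason--Pfister theorem. We conclude that
$$f(B)=(d)\big(w_3(\rho_1)+w_3(\rho_y)\big).$$

\smallskip
\noindent{\em Step 3.} Let $\sigma$ be the nontrivial automorphism of
$L/K$. For $s\in L^\times$, the binary form $\tr_{L/K}\qf s$ has
determinant $aN_{L/K}(s)$. Its class $\omega(s)=w_2(\tr_{L/K}\qf s)$ is
therefore a multiple of $(aN_{L/K}(s))$, so that $(a)\omega(s)=0$.
Moreover $\omega(s)$ restricts to $(s)(\sigma s)$ over $L$. For
$\beta=\qf{s,t}$, the projection formula gives
\begin{align*}
w_3(\tr_{L/K}\beta)&=(N_{L/K}(s))\,\omega(t)+(N_{L/K}(t))\,\omega(s)\\
&=\cor_{L/K}\big(w_2(\beta)\cdot\sigma w_1(\beta)\big).
\end{align*}
For $\rho_1$ we take $\beta=\qf{1,z}$, and find $w_3(\rho_1)=0$. For
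$\rho_y$ we take $\beta=\tr_{L'/L}\qf y=\qf{\alpha,\alpha zb}$. Thus
$$f(B)=\cor_{L/K}\big((d)(\alpha)(zb)(\sigma z\cdot\sigma b)\big).$$
The class $[B_L]$ is fixed by $\sigma$, so $(d)(\sigma b)=(d)(b)$. Also
$(zb)(b)=0$, as $b$ is a norm from $L(\sqrt z)$. We are left with
$$f(B)=\cor_{L/K}\big((\sigma z)(d)(\alpha)(zb)\big).$$

\smallskip
\noindent{\em Step 4.} The Steinberg relation
$(-\sqrt z/\alpha)(y/\alpha)=0$ gives $(\sqrt z)(y)=(\alpha)(y\sqrt z)$,
whose corestriction to $L$ is $(\alpha)(zb)$. We now pass to
coefficients in $\Q/\Z$, and use the action of Milnor $K$-theory, in
which $\C^\times$ acts as zero. We have
$$(d)(\alpha)(zb)=\cor_{L'/L}\big(\{\sqrt z\}\cdot[A_{L'}]\big)
=\{z\}\cdot[A_L],$$
and so
$$f(B)=N_{L/K}\{\sigma z,z\}\cdot[A].$$
Put $t=z+\sigma z$. If $t=0$, then $\{\sigma z,z\}=0$. Otherwise
$\{\sigma z/t,z/t\}=0$, so that
$\{\sigma z,z\}=\{\sigma z,t\}+\{t,z\}$, and the norm of this element is
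$\{N_{L/K}(z),t\}+\{t,N_{L/K}(z)\}=0$.
\end{proof}

\section{Transfers}\label{sec:transfer}

\subsection{Subgroups of maximal rank}\label{subsec:maxrank}

Let $G$ be connected and reductive, with maximal torus $T$ and Weyl
group $W$. Let $H$ be a closed subgroup containing $T$, possibly
disconnected, and put $W_H=N_H(T)/T$. We define
$$\tr:R(H)\to R(T)^W=R(G),\qquad x\mapsto\sum_{w\in W/W_H}w(x|_T).$$
The next lemma is a $K$-theoretic form of the Becker--Gottlieb
transfer. Its proof adapts an argument of Totaro for Chow groups, see
\cite{vezzosi}.

\begin{lem}\label{lem:transfer}
The map $\tr$ sends $F^iR(H)$ into $F^iR(G)$.
\end{lem}

\begin{proof}
By equivariant resolution of singularities, $G/H$ is open and dense in
a smooth projective $G$-variety $Y$, with complement a simple normal
crossing divisor $D$. Filter $K_0^G(Y)=K_0^G(Y\times V)$ by the
codimension of supports, for $V$ as in \S\ref{subsec:class}. As
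equivariant coherent sheaves can be extended, an element $x\in F^iR(H)$
is the restriction to $G/H$ of some $\tilde x\in F^iK_0^G(Y)$.

Put $\epsilon=\lambda_{-1}(\Omega^1_Y(\log D))$. Multiplication by
$\epsilon$ raises the filtration by $\dim Y$, and the pushforward to a
point lowers it by at most $\dim Y$. So the equivariant Euler
characteristic of $\tilde x\epsilon$ lies in $F^iR(G)$.

We compute it with the Lefschetz formula for $T$ \cite{thomason}. The
fixed points in $G/H$ are the points $wH$, for $w\in W/W_H$. At such a
point $\epsilon$ cancels the denominator, and the contribution is
$w(x|_T)$. Any other component of $Y^T$ lies in a component $D_j$ of
$D$. The residue is an equivariant surjection from
$\Omega^1_Y(\log D)|_{D_j}$ onto the trivial line bundle, so $\epsilon$
restricts to zero on $D_j$. These components contribute nothing, and
the Euler characteristic is $\tr(x)$.
\end{proof}

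The ring $R(\PGL_n)$ consists of the symmetric Laurent polynomials in
$x_1,\ldots,x_n$ which are homogeneous of degree $0$. We put
$$\Lambda_n=R(\PGL_n)/(\Z+F^4).$$
By proposition \ref{prop:theta}, the torsion subgroup $T_n$ of
$\Lambda_n$ is isomorphic to $Inv^4(\PGL_n)$. The lemma provides two
kinds of maps between these groups.

For $2\le m\le n$, the subgroup $(\GL_m\times\GL_{n-m})/\Gm$ of $\PGL_n$
maps to $\PGL_m$. Pullback followed by transfer defines
$$S_m^n:\Lambda_m\to\Lambda_n.$$
This map sums a symmetric function of $m$ variables over all the
subsets with $m$ elements. Clearly
$$S_m^nS_s^m=\binom{n-s}{m-s}S_s^n.\qquad(*)$$

Now let $p$ be a prime, and $n=pN$. The subgroup
$(\GL_p\wr\Sym_N)/\Gm$ of $\PGL_n$ maps to the group of monomial
matrices in $\PGL_N$, by taking the determinant of each block. Pullback
followed by transfer defines
$$\Phi:\Lambda_N\to\Lambda_n.$$
Here we sum over all the partitions of $\{1,\ldots,n\}$ into blocks of
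size $p$, substituting for the $N$ variables the products of the $x_i$
over the blocks. The number of partitions of $pk$ points into blocks of
size $p$ is prime to $p$. Hence
$$\Phi S_s^N=\kappa\,S_{ps}^n\Phi,\qquad(**)$$
where $\kappa$ is an integer prime to $p$.

\subsection{Generators}

{\em From now on $p$ is a fixed prime, and the groups $\Lambda_n$ and
$T_n$ are localized at $p$.}

For $\chi\in\Z^n$ with $\sum\chi_i=0$, let $[\chi]$ be the sum of the
monomials in the $\Sym_n$-orbit of $x^\chi$. These elements form a basis
of $R(\PGL_n)$. We say that $\chi$ is {\em of the first kind} if some
integer occurs among its coordinates with a multiplicity prime to $p$.

\begin{lem}\label{lem:gen}
Let $n=pN$ with $N\ge 2$. If $\chi$ is of the first kind, then $[\chi]$
lies in $\sum_{s=2}^4S_s^n\Lambda_s$. Moreover
$$\Lambda_n=S_2^n\Lambda_2+S_3^n\Lambda_3+S_4^n\Lambda_4+\Phi\Lambda_N.$$
\end{lem}

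\begin{proof}
Suppose that $\chi_1$ occurs with multiplicity $r$ prime to $p$. Then
$r[\chi]$ is the transfer of the sum of the $\Sym_{n-1}$-orbit of
$x^\chi$, from the subgroup
$(\GL_1\times\GL_{n-1})/\Gm\cong\GL_{n-1}$. Put $y_j=x_j/x_1-1$ for
$j\ge 2$. The $i$-th elementary symmetric function of the $y_j$ is a
$K$-theoretic Chern class, and lies in $F^i$. So $R(\GL_{n-1})/F^4$ is
spanned by the monomial symmetric functions of degree $\le 3$ in the
$y_j$. Take a nonconstant one, whose monomials involve $s-1$ variables,
so that $2\le s\le 4$. Its transfer is the image under $S_s^n$ of the
element of $R(\PGL_s)$ defined by the same formula. This proves the
first statement.

If $\chi$ is not of the first kind, it is obtained, up to order, by
repeating $p$ times each coordinate of some $\psi\in\Z^N$. Then
$\Phi[\psi]=\kappa[\chi]$, where $\kappa$ counts the partitions into
blocks of size $p$ on which $\chi$ is constant. This number is prime to
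$p$.
\end{proof}

It is easy to describe $\Lambda_n$ modulo torsion. For
$x=\sum n_\chi x^\chi$ in $R(\PGL_n)$, put
$$\nu(x)=\Big(\frac12\sum n_\chi\chi_1^2,\ \frac16\sum
n_\chi\chi_1^3\Big).$$
Both entries are integers, because $\sum n_\chi\chi_1=0$. By symmetry
$s_1(x)=0$, and $s_2(x)$, $s_3(x)$ are multiples of the power sums of
degrees $2$ and $3$. They vanish if and only if $\nu(x)=0$. So lemma
\ref{lem:ch} gives an exact sequence
$$0\longrightarrow T_n\longrightarrow\Lambda_n
\stackrel{\nu}{\longrightarrow}\Z_{(p)}^2.$$

Let $E_j=[(-j,1,\ldots,1,0,\ldots,0)]$, with $j$ coordinates equal to
$1$. Then $E_j=S_{j+1}^nE_j$, and more generally $S_m^nE_j$ is a
multiple of $E_j$. A direct count gives
$$\nu(E_1)=(n-1,0),\quad\nu(E_2)=\binom{n-1}{2}(3,-1),\quad
\nu(E_3)=\binom{n-1}{3}(6,-4).$$
Writing $\Lambda_n^0$ for the submodule spanned by $E_1$ and $E_2$, we
deduce:

\begin{lem}\label{lem:split}
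Suppose that $p$ is odd and divides $n$, or that $p=2$ and $4$ divides
$n$. Then $\nu$ maps $\Lambda_n^0$ isomorphically onto $\Z_{(p)}^2$,
and $\Lambda_n=\Lambda_n^0\oplus T_n$.\qed
\end{lem}

\section{End of the computation}\label{sec:end}

\subsection{Odd primes}

By lemma \ref{lem:primary}, we are free to multiply $n$ by an integer
prime to $p$. It is convenient to take $n=2p^k$.

\begin{prop}\label{prop:odd}
If $p$ is odd, then $T_n=0$ for all $n$.
\end{prop}

\begin{proof}
By lemmas \ref{lem:primary} and \ref{lem:split}, we have
$\Lambda_m=\Lambda_m^0$ for $m=2p$ and $m=4p$. We argue by induction on
$k$, for $n=2p^k$ with $k\ge 2$, and we put $N=n/p$. Since
$S_m^n\Lambda_m^0\subset\Lambda_n^0$, it is enough to prove that
$$\Lambda_n=S_{2p}^n\Lambda_{2p}+S_{4p}^n\Lambda_{4p}.$$

As $p^2$ divides $n$, we have for $2\le s\le 4$ the congruence
$$\binom{n-s}{2p-s}\equiv\pm\binom{2p-1}{s-1}\mod p.$$
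The coefficient on the right is congruent to $\pm1$ if $p\ge 5$, and it
is equal to $5$ or $10$ if $p=3$. So $(*)$ shows that
$S_s^n\Lambda_s\subset S_{2p}^n\Lambda_{2p}$.

By induction $\nu$ is injective on $\Lambda_N$. The number
$\binom{N-1}{3}$ is prime to $p$: it is $10$ if $N=6$, and it is
congruent to $-1$ otherwise. Thus $E_1$ and $E_3$ generate $\Lambda_N$.
By $(**)$, we have $\Phi E_1\in S_{2p}^n\Lambda_{2p}$ and
$\Phi E_3\in S_{4p}^n\Lambda_{4p}$. We conclude with lemma
\ref{lem:gen}.
\end{proof}

\subsection{The prime $2$}

We now take $p=2$. When $4$ divides $n$, the integers $\binom{n-2}{2}$
and $n-3$ are odd. So $(*)$ and lemma \ref{lem:gen} show that
$S_4^n\Lambda_4$ contains $[\chi]$ for every $\chi$ of the first kind,
and that
$$\Lambda_n=S_4^n\Lambda_4+\Phi\Lambda_{n/2}.\qquad(\dagger\dagger)$$

\begin{lem}\label{lem:eight}
The map $S_4^8:\Lambda_4\to\Lambda_8$ is surjective.
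\end{lem}

\begin{proof}
Let $Q$ be its cokernel. By $(\dagger\dagger)$, the map $\Phi$ induces
a surjection $\Lambda_4\to Q$, and by $(**)$ this surjection kills
$E_1$.

\smallskip
\noindent{\em Step 1.} We claim that $\Phi(T_4)=0$. By lemma
\ref{lem:four}, the group $T_4$ is generated by $\theta(f)$. Let
$H=(\GL_2\wr\Sym_4)/\Gm$. An $H$-torsor defines an algebra $A$ of degree
$8$ through $H\to\PGL_8$, and an algebra $B$ of degree $4$ through
$H\to\PGL_4$. The homomorphism $\GL_2\wr\Sym_4\to\GL_4$ squares the
scalars, so $[B]=2[A]$. By proposition \ref{prop:square}, the pullback
of $f$ to $Inv^4(H)$ is zero. Since $\theta$ is natural, so is the
pullback of $\theta(f)$ to $R(H)/F^4$. This proves the claim.

It follows that $Q$ is cyclic, and is generated by $\Phi(E)$ for any
$E\in\Lambda_4$ such that the second entry of $\nu(E)$ is odd.

\smallskip
\noindent{\em Step 2.} Let $M=(\GL_2\times\GL_6)/\Gm$. Let $V_2$ and
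$V_6$ be the standard representations of the two factors, and put
$\delta=\det V_2$. We consider the following representations of $M$:
$$\eta=\delta^{-3}\det V_6,\quad X=\delta^{-1}{\textstyle\bigwedge^2}V_6,
\quad Y=\delta^{-1}V_2\otimes V_6,\quad
U=\delta^{-1}\mathrm{Sym}^2V_2.$$
Choose coordinates on the Lie algebra of the maximal torus in which the
weights of $V_2$ are $\pm u$ and those of $V_6$ are $v_1,\ldots,v_6$.
With $P_i=\sum_jv_j^i$, we find:
$$\begin{array}{c|cccc}
 & X & Y & U & \eta\\ \hline
s_0 & 15 & 12 & 3 & 1\\
s_1 & 5P_1 & 2P_1 & 0 & P_1\\
s_2 & 4P_2+P_1^2 & 2P_2+12u^2 & 8u^2 & P_1^2
\end{array}$$
By lemma \ref{lem:ch}, the element $\xi=X-2Y+3U-\eta+1$ lies in
$F^3R(M)$. So $(\eta-1)\xi$ lies in $F^4R(M)$, and its transfer is zero
in $\Lambda_8$ by lemma \ref{lem:transfer}.

\smallskip
\noindent{\em Step 3.} Since $U=1+x_1/x_2+x_2/x_1$, we have
$$(\eta-1)\xi\equiv\eta X+X+\eta+\eta^2+(\eta+1)(x_1/x_2+x_2/x_1)\mod
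2R(M).$$
The transfer of the last term is $[(-2,-4,1,1,1,1,1,1)]+E_1$. Both
weights are of the first kind, so it vanishes in $Q$. The transfers of
the four other terms are the elements $[\chi]$, where $\chi$ is
obtained by repeating twice each coordinate of
$$(-4,2,1,1),\quad(-1,1,0,0),\quad(-3,1,1,1),\quad(-6,2,2,2)$$
respectively. Let $E\in\Lambda_4$ be the sum of the elements $[\psi]$
for these four weights $\psi$. We saw in the proof of lemma
\ref{lem:gen} that $\Phi[\psi]$ is an odd multiple of $[\chi]$. Hence
the image of $\Phi(E)$ lies in $2Q$.

On the other hand, the second entry of $\nu(E)$ is $-27+0-4-32$, which
is odd. By Step 1, $\Phi(E)$ generates $Q$. So $Q=2Q$, and $Q=0$ by
Nakayama's lemma.
\end{proof}

\begin{prop}\label{prop:two}
If $p=2$, then $T_n$ has order at most $2$ for all $n$.
\end{prop}

\begin{proof}
By lemmas \ref{lem:primary} and \ref{lem:four}, we may assume that
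$n=2^k$ with $k\ge 3$. We show by induction that $S_4^n$ is surjective.
The case $n=8$ is lemma \ref{lem:eight}. For $n=2N\ge 16$, we use in
turn the induction hypothesis, $(**)$, lemma \ref{lem:eight} and $(*)$:
$$\Phi\Lambda_N=\Phi S_4^N\Lambda_4\subset S_8^n\Lambda_8
=S_8^nS_4^8\Lambda_4\subset S_4^n\Lambda_4.$$
Surjectivity now follows from $(\dagger\dagger)$.

Thus $\Lambda_n=\Lambda_n^0+S_4^nT_4$. By lemma \ref{lem:split} we have
$T_n=S_4^nT_4$, and $T_4$ has order $2$.
\end{proof}

\subsection{Applications}

\begin{thm}\label{thm:main}
If $4$ divides $n$, then $Inv^4(\PGL_n)=\{0,f\}$ with $f\ne 0$.
Otherwise $Inv^4(\PGL_n)=0$.
\end{thm}

\begin{proof}
By propositions \ref{prop:theta}, \ref{prop:odd} and \ref{prop:two},
the group has order at most $2$. If $4$ does not divide $n$, it is zero
by lemma \ref{lem:primary}. If $4$ divides $n$, then $f\ne 0$ by
$(\dagger)$.
\end{proof}

\begin{coro}\label{coro:nr}
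For every $n$, we have $H^4_\nr(C_n)=0$. The same holds with
coefficients in $\Z/m$, for any $m$.
\end{coro}

\begin{proof}
We refer to \cite{ct} for the general properties of unramified
cohomology. By the no-name lemma, $C_n$ is stably isomorphic to the
function field of $B\PGL_n$. So $H^4_\nr(C_n)$ is the group
$H^0(\overline X,\mathcal{H}^4)$, where $\overline X$ is a smooth
compactification of $B\PGL_n$, and it is a subgroup of $Inv^4(\PGL_n)$.

Every algebra of degree $n$ over a field $K$ comes from a $K$-point of
$B\PGL_n$. As $\overline X$ is proper, an invariant in this subgroup
takes its values in $H^4_\nr(K)$, which is zero when $K$ is rational
over $\C$. By $(\dagger)$, the subgroup does not contain $f$.
\end{proof}

For $n$ an odd prime, the next statement is contained in the
computations of Vezzosi \cite{vezzosi} and Vistoli \cite{vistoli}.

\begin{coro}\label{coro:chow}
Let $n\ge 3$, and write $\gcd(4,n)=2^r$. Then
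$$CH^3B\PGL_n\cong\Z\oplus(\Z/2)^r.$$
The cycle map $CH^3B\PGL_n\to H^6(B\PGL_n,\Z)$ has a kernel of order $2$
if $4$ divides $n$, and it is injective otherwise.
\end{coro}

\begin{proof}
The torsion subgroup and the kernel of the cycle map are given by
proposition \ref{prop:theta} and theorem \ref{thm:main}. Modulo torsion,
$CH^3B\PGL_n$ is isomorphic to $F^3/F^4$ modulo torsion, which the
second entry of $\nu$ embeds in $\Z$. It is nonzero, since the Weyl group
has an invariant of degree $3$.
\end{proof}

\end{document}
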